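\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\mathrm{Re}\,}\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}\newcommand{\HH}{\mathcal{H}}\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathscr{B}}\newcommand{\OO}{\mathscr{O}}\newcommand{\A}{\mathbf{A}}
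\newcommand{\Op}{\mathrm{Op}}\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\supp}{supp}

\title[Purely magnetic tunneling]{Purely magnetic tunneling\\ in every even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the gap between the two lowest eigenvalues of the semiclassical magnetic Laplacian on $\R^{2n}$ when the field has two symmetric wells. For every $n$, we prove a tunneling formula on an open set of analytic fields, with no symmetry required beyond the one exchanging the wells. The exponents are circulations of the vector potential along complex orbits of the guiding center. For mirror-symmetric fields the exponent is a Finsler distance, and no assumption on its geodesics is needed. The method also gives tunneling formulas for non-radial electric wells in a constant magnetic field of arbitrary strength, in any dimension.
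\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Without magnetic field, the splitting of the groundstate in a symmetric double well has been understood since the works of Simon \cite{Si} and Helffer--Sj\"ostrand \cite{HS84}. Their theory holds in any dimension. Its exponent is a distance between the wells, and when the minimal geodesic is unique and non-degenerate, the tunneling formula survives every small symmetric perturbation of the potential. We look for a magnetic theory with these three features.

For electric wells in a \emph{small} magnetic field, such a theory was obtained in \cite{HS87}. For stronger fields, tunneling estimates were proved for radial wells in the plane \cite{FSW22,HK,Mo24}. Radiality is a real restriction there: for non-radial smooth wells the gap may vanish \cite{FSWa}, even for infinitely many values of $h$ \cite{BFG}, and general lower bounds hold only outside an exceptional set of parameters \cite{FSWb}.

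When the wells are minima of a non-vanishing magnetic field, the first formula is due to Fournais, Morin and Raymond \cite{FMR}, who treat radial wells. With Guedes Bonthonneau \cite{FGMR}, they then treated partially analytic fields with mild variations and two mirror symmetries, whose wells are joined by a purely imaginary level curve. Both results are two-dimensional, and neither class of fields is open. In higher dimensions the low-lying eigenvalues have known expansions \cite{Mo22}, but we are not aware of any formula for the splitting.

\subsection{The purely magnetic tunneling result}
For $r,R>0$, consider the tube
\[\T=\{(x,y)\in\C^n\times\C^n : |\Im x|<r,\ |\Im y|<R\}.\]
Let $\HH(\T)$ be the space of bounded holomorphic functions on $\T$, with the supremum norm $\|\cdot\|_\T$. We call a function or a tensor \emph{real} if it is real on $\R^{2n}$, and \emph{symmetric} if it is invariant under $(x,y)\mapsto(-x,-y)$.

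\begin{definition}\label{def.adm}
A real function $p\in\HH(\T)$, even in $x$ and even in $y$, is an \emph{admissible double well} if the following three conditions hold for some $R_0\in(0,R)$.
\begin{enumerate}[\rm (a)]
\item On $\R^{2n}$, $p$ is non-negative and $\liminf_\infty p>0$. It vanishes at exactly two points $(x_\ell,0)$ and $(x_r,0)=(-x_\ell,0)$, where its Hessian is positive definite.
\item For all real $x,y,q$ with $|q|\leq R_0$,
\[\Re p(x,y+iq)\geq p(x,iq),\qquad \partial_y^2p(x,iq)>0.\]
\end{enumerate}
Then $q\mapsto p(x,iq)$ is real, even and strictly concave, so the set
\[K(x)=\{q\in\R^n : |q|\leq R_0,\ p(x,iq)\geq0\}\]
is convex. Give a curve $x(t)$ the length $\int\max_{q\in K(x(t))}q\cdot\dot x(t)\,\dd t$, and let $d$ be the resulting distance on $\R^n$. Set
\[d_\ell=d(x_\ell,\cdot),\quad d_r=d(x_r,\cdot),\quad S=d(x_\ell,x_r),\quad \Gamma=\{d_\ell+d_r=S\}.\]
Thus $\Gamma$ is the union of the minimal geodesics between the wells.
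\begin{enumerate}[\rm (a)]\setcounter{enumi}{2}
\item If $x\in\Gamma$ and $|q|=R_0$, then $p(x,iq)<0$.
\end{enumerate}
\end{definition}

By Lemma \ref{lem.geo} below, $d_\ell+d_r$ is analytic near $\Gamma\cap\{d_\ell=S/2\}$. We say that the minimal geodesics are \emph{non-degenerate} if its Hessian has rank $n-1$ at each point of this set. They are then finite in number, and we denote this number by $J$.

Given a Riemannian metric $g$ and a real one-form $\A$ on $\R^{2n}$, the magnetic Laplacian $\mathscr L_h$ is the operator associated with the quadratic form
\[\int_{\R^{2n}}|(-ih\,\dd-\A)u|_g^2\,\dd\mathrm{vol}_g.\]
Let $\pm i\beta_1,\dots,\pm i\beta_n$, with $\beta_j>0$, be the eigenvalues of $g^{-1}\dd\A$. The \emph{magnetic intensity} is $b=\beta_1+\dots+\beta_n$, and the wells are the points where it equals $b_0=\min b$.

We describe the reference field in Darboux coordinates, so that all the geometry is carried by the metric. For instance, a Euclidean potential $\sum A_j(x,y)\dd x_j$ takes the form below in the chart $(x,A(x,y))$.

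\begin{assumption}\label{hyp}
We have $\A^0=y\cdot\dd x$, and the metric $g^0$ has the following properties, for some $c_0>0$.
\begin{enumerate}[\rm (1)]
\item The reflections $x\mapsto-x$ and $y\mapsto-y$ are isometries.
\item The matrix $G^0=(g^0)^{-1}$ has entries in $\HH(\T)$, and $\Re G^0\geq c_0$ on $\T$. The $\beta_j$ are then defined on $\T$ by the condition $\Re\beta_j>0$, and $b\in\HH(\T)$. We require that $\Re(b+2\beta_j)\geq b_0+c_0$ on $\T$, for all $j$.
\item The function $b-b_0$ is an admissible double well.
\end{enumerate}
\end{assumption}

Let $\lambda_1(h)\leq\lambda_2(h)$ be the two lowest eigenvalues of $\mathscr L_h$. Our main result is the following.

\begin{theorem}\label{thm.main}
Let $(g^0,\A^0)$ satisfy Assumption \ref{hyp}.
\begin{enumerate}[\rm (i)]
\item For $(g,\A)=(g^0,\A^0)$, there are $c>0$, $\alpha\in\mathbb Q$ and an integer $k\geq0$ such that
\[\lambda_2(h)-\lambda_1(h)\underset{h\to0}{\sim}c\,h^\alpha|\ln h|^ke^{-S/h}.\]
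\item If the minimal geodesics are non-degenerate, there is $\delta>0$ such that, for every real symmetric pair $(g,\A)$ with $\|g^{-1}-G^0\|_\T+\|\A-\A^0\|_\T\leq\delta$,
\[\lambda_2(h)-\lambda_1(h)=h^{\frac32}\Big|\sum_{j=1}^J\big(c_j+o(1)\big)e^{-S_j/h}\Big|,\qquad S_j=-i\int_{\gamma_j}\A.\]
Here $c_j\neq0$, and $\gamma_j\subset\{b=b_0\}\subset\C^{2n}$ is an orbit, in imaginary time, of the Hamiltonian flow of $b$ for the symplectic form $\dd\A$. It runs from the left well to the right well, and $S_j\to S$ as $\delta\to0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every $n\geq1$, there is a non-empty open set of real symmetric one-forms $\mathbf a$ with coefficients in $\HH(\T)$, for a suitable tube $\T$, such that the Euclidean magnetic Laplacian on $\R^{2n}$ with potential $\A=y\cdot\dd x+\mathbf a$ satisfies
\[\lambda_2(h)-\lambda_1(h)\underset{h\to0}{\sim}c\,h^{\frac32}e^{-S(\A)/h},\qquad c>0,\quad S(\A)=\Im\int_{\gamma_1}\A>0.\]
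\end{corollary}

A few comments are in order.
\begin{enumerate}
\item The distance $d$ plays the role of the Agmon distance. It is a Finsler distance in half of the variables, read off from the magnetic intensity at complex points.
\item The perturbations in (ii) may break both mirror symmetries. The $S_j$ are then complex in general, and the terms may interfere when $J\geq2$. The constants $c_j$ are given in \eqref{eq.cj}.
\item The real variations of the field need not be small. For a uniformly elliptic metric which is bounded and holomorphic in some tube, (2) holds in every sufficiently thin tube. Condition (c) then limits the height of the barrier.
\item When $n=1$, $S$ is the exponent found in \cite{FGMR}. We assume more analyticity than \cite{FMR,FGMR}, so our theorem does not contain theirs. It also says nothing about purely magnetic wells in odd dimension.
\end{enumerate}

\subsection{Electric wells in a field of arbitrary strength}
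Let $\mathsf B$ be any real $m\times n$ matrix. On $\R^n_x\times\R^m_y$, consider
\[\mathscr P_h=-h^2\Delta_x+|{-ih\nabla_y}-\mathsf Bx|^2+V(x,y).\]
This covers every constant field in dimensions two and three. Let $V^0$ be real, even in $x$ and even in $y$, and suppose that it belongs to $\HH(\T)$ for some $r$ and every $R$ (now $\T\subset\C^n\times\C^m$). Assume that it satisfies (a), and (b) for every $R_0$. An example is, up to an additive constant,
\[V^0=-e^{-|x-a|^2-|y|^2}-e^{-|x+a|^2-|y|^2},\qquad |a|^2>\tfrac12.\]
Define the distance $d$ on $\R^n_x\times\R^m_\eta$ as above, from the convex sets
\begin{equation}\label{eq.Kel}
K(x,\eta)=\{(q_1,q_2)\in\R^n\times\R^m : |q_1|^2-V^0(x,iq_2)\leq|\eta-\mathsf Bx|^2\}.
\end{equation}
The wells are now $(x_\ell,\mathsf Bx_\ell)$ and $(x_r,\mathsf Bx_r)$, and $S$ is their distance.

\begin{theorem}\label{thm.el}
For every $\mathsf B$, the conclusion of Theorem \ref{thm.main}\,{\rm(i)} holds for $\mathscr P_h$ with $V=V^0$. If the minimal geodesics are non-degenerate, there are $R,\delta>0$ such that, for every real symmetric $V$ with $\|V-V^0\|_\T\leq\delta$,
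\[\lambda_2(h)-\lambda_1(h)=h^{\frac12}\Big|\sum_{j=1}^J\big(c_j+o(1)\big)e^{-S_j/h}\Big|,\qquad c_j\neq0,\]
where $iS_j$ are the actions of complex classical orbits joining the wells.
\end{theorem}

In the plane, Proposition \ref{prop.plane} gives a non-degenerate example with $J=1$ for every $\mathsf B\neq0$. Hence, at every field strength, a one-term tunneling formula holds on a non-empty open set of analytic double wells.

\subsection{Organization and strategy}
In Section \ref{sec.red}, we reduce both problems to a scalar operator with a holomorphic symbol. The reduction is exact, because it is carried out for all complex translates of the operator at once. The underlying normal form and Grushin problem are those of \cite{HKo,FGMR}, written in dimension $2n$.

Sections \ref{sec.one}--\ref{sec.int} treat the scalar operator along the lines of \cite{HS84}. Finsler distances and commutator formulas for the interaction were used for other non-local operators in \cite{HP,KR}; see also \cite{DR}. Our Agmon estimates lose a factor $e^{\epsilon/h}$, which makes them stable under perturbation. We compensate with a WKB quasimode whose relative error is $e^{-c/h}$ along the geodesics, with $c$ independent of $\epsilon$. The idea of combining analytic WKB constructions with a perturbation argument goes back to \cite{HS87}. Our estimate of the WKB series is a version of the nested-domain method of \cite{Sj82,HS84}; see \cite{MS,Del} for related constructions near a well. The interaction integral is computed in Section \ref{sec.int} by moving its contour to the complex orbits $\gamma_j$. Such orbits appear at a formal level in the physics literature \cite{JK}. Section \ref{sec.ex} contains the examples.

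\section{Reduction to a scalar operator}\label{sec.red}

We write $\Op$ for the semiclassical Weyl quantization on $\R^n$, with $y$ as the momentum variable. This section deduces Theorems \ref{thm.main} and \ref{thm.el} from the following statement.

\begin{theorem}\label{thm.scal}
Let $p^0$ be an admissible double well and $C_0>0$. Let $P=\Op(p_0+hp_1)$, where $p_0,p_1\in\HH(\T)$ are real and symmetric and $\min_{\R^{2n}}p_0=0$. We allow $p_1$ to depend on $h$, provided that $\|p_1\|_\T\leq C_0$ and that $p_1$ converges uniformly as $h\to0$.
\begin{enumerate}[\rm (i)]
\item If $p_0=p^0$ and $p_1$ is even in $y$, then $\lambda_2(P)-\lambda_1(P)\sim c\,h^\alpha|\ln h|^ke^{-S/h}$, with $c,\alpha,k$ as in Theorem \ref{thm.main}\,{\rm(i)}, up to a shift of $\alpha$.
\item If the minimal geodesics are non-degenerate, there is $\delta>0$ such that, when $\|p_0-p^0\|_\T\leq\delta$,
\[\lambda_2(P)-\lambda_1(P)=h^{\frac12}\Big|\sum_{j=1}^J\big(c_j+o(1)\big)e^{-S_j/h}\Big|,\qquad S_j=-i\int_{\gamma_j}y\cdot\dd x.\]
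Here $c_j\neq0$, $\gamma_j$ is an imaginary-time orbit of $p_0$ joining its two minima, and $S_j\to S$ as $\delta\to0$.
\end{enumerate}
In both cases $\lambda_1(P)$ and $\lambda_2(P)$ are discrete eigenvalues of size $\OO(h)$.
\end{theorem}

We use the standard calculus of \cite[Chapters 4 and 8]{Zw}. We shall shrink $\T$ finitely many times without mention, always keeping $R>R_0$.

For $\zeta\in\R^{2n}$, let $T_\zeta$ be the phase space translation, so that $T_\zeta\Op(p)T_\zeta^{-1}=\Op(p(\cdot+\zeta))$. Let $\mathcal A$ be the Banach algebra of the operators $Q$ for which $\zeta\mapsto T_\zeta QT_\zeta^{-1}$ has a bounded holomorphic extension to $\T$. The Calder\'on--Vaillancourt theorem gives $\Op(\HH(\T))\subset\mathcal A$. Conversely, let $Q\in\mathcal A$. Cauchy's inequalities in $\zeta$ bound the commutators in Beals' theorem, so $T_\zeta QT_\zeta^{-1}=\Op(q_\zeta)$, and $\zeta\mapsto q_\zeta(0)$ is a bounded holomorphic extension of the symbol of $Q$. Hence, up to shrinking $\T$,
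\begin{equation}\label{eq.beals}
\mathcal A=\Op(\HH(\T)),\quad\text{with bounds uniform in }h.
\end{equation}

\subsection{Proof of Theorem \ref{thm.main}}
We first remove the perturbation $\mathbf a=\A-\A^0$ by Moser's argument. Let $\kappa$ be the time-one flow of the vector field $v_s$ defined by $\iota_{v_s}\dd(\A^0+s\mathbf a)=-\mathbf a$. It is real, odd, holomorphic and $\OO(\delta)$-close to the identity, and $\kappa^*\A-\A^0$ is the differential of an even function. The spectrum is unchanged by $\kappa$ and by this change of gauge. So is the circulation along a curve with opposite endpoints. We may therefore assume that $\A=\A^0$ and that $G=g^{-1}$ is $\OO(\delta)$-close to $G^0$. From now on, $b$ and $b_0$ refer to $G$.

\begin{proposition}\label{prop.eff}
For $h$ small and $z$ in a fixed complex neighborhood of $[0,b_0+c_0/2]$, there is an operator
\[E(z)=\Op\big(b-z+h\,e(\cdot,z)+\OO(h^{3/2})\big),\]
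holomorphic in $z$, such that $\mathscr L_h-hz$ is invertible if and only if $E(z)$ is, and their kernels have the same dimension. The function $e$ and the remainder are bounded in $\HH(\T)$, uniformly for $G$ near $G^0$. For real $z$ the symbol is real and symmetric, and it is even in $y$ if $G=G^0$.
\end{proposition}

\begin{proof}
\emph{Normal form.} After conjugation by the square root of the Riemannian density, $\mathscr L_h$ becomes $\pi\cdot G\pi+h^2W$ on $L^2(\dd x\,\dd y)$, with $\pi=(hD_x-y,hD_y)$ and $W\in\HH(\T)$. The operators $X=x-hD_y$ and $\Xi=hD_x$ commute with $\pi$, and $[X_j,\Xi_k]=ih\delta_{jk}$. Hence there is a metaplectic transformation onto $L^2(\R^n_X;L^2(\R^n_t))$ under which
\[\Xi=hD_X,\qquad \pi=\sqrt h\,Z,\quad Z=(D_t,t),\qquad (x,y)=(X,\Xi)+\sqrt h\,(t,-D_t).\]
Thus $\mathscr L_h$ is unitarily equivalent to $h\,\Op(M)$, where
\[M(\zeta)=Z\cdot G\big(\zeta+\sqrt h(t,-D_t)\big)Z+h\,W\big(\zeta+\sqrt h(t,-D_t)\big),\]
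with Weyl quantization in $t$.

Let $\B^s$ be the Sobolev space of order $s\in\mathbb Z$ associated with $(Z\cdot Z)^{1/2}$. Only finitely many $s$ will be used. The commutators of $Z$ with the quantization of $G$ are $\sqrt h$ times operators of the same form. So $M$ is holomorphic and bounded on $\T$, with values in $\mathcal L(\B^{s+2},\B^s)$. By Taylor's formula, for $N\leq3$,
\begin{equation}\label{eq.taylor}
M=\sum_{j<N}h^{j/2}M_j+\OO(h^{N/2})\quad\text{in }\mathcal L(\B^{s+2+N},\B^s).
\end{equation}
Here $M_0=Z\cdot G(\zeta)Z$, and $M_1$ is a polynomial in $Z$ which is odd under $t\mapsto-t$.

Since $\Re G\geq c_0/2$, G\aa rding's inequality shows that $M+1$ is uniformly coercive on $\B^1$. Commuting with $Z$, we find that $(M+1)^{-1}:\B^{s-1}\to\B^{s+1}$ is uniformly bounded for $s\geq0$. The resolvent identity and \eqref{eq.taylor} then give
\begin{equation}\label{eq.res}
(M+1)^{-1}-(M_0+1)^{-1}=\OO(\sqrt h)\quad\text{in }\mathcal L(\B^s).
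\end{equation}

\emph{The Grushin problem for the symbol.} By \cite[Theorem 3.5]{Sj74}, the spectrum of $M_0$ consists of the numbers $\sum(2k_j+1)\beta_j$, $k_j\in\mathbb N$. The eigenvalue $b$ is simple, with a Gaussian eigenfunction $\psi_G$ depending holomorphically on the matrix $G$. We normalize it by $\langle\psi_G,\psi_{\bar G}\rangle=1$ and by $\psi_G(0)>0$ for real $G$. Set
\[\mathcal G(\zeta)=\begin{pmatrix}M(\zeta)-z&\psi_{G(\zeta)}\\ \langle\,\cdot\,,\psi_{\overline{G(\zeta)}}\rangle&0\end{pmatrix}:\B^{s+2}\oplus\C\to\B^s\oplus\C.\]
By Assumption \ref{hyp}\,(2), $z$ stays away from the eigenvalues of $M_0$ other than $b$. So $\mathcal G$ is invertible for $h=0$, and the lower right entry of its inverse is $z-b$. The bound on the inverse is uniform, because $G(\T)$ is relatively compact among the matrices with positive real part. Multiplying the first row by $(M+1)^{-1}$ and using \eqref{eq.res}, we see that $\mathcal G$ remains uniformly invertible for small $h$.

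We expand $\mathcal G^{-1}$ by the resolvent identity and \eqref{eq.taylor}. The loss of regularity is harmless, since $\psi_G$ lies in every $\B^s$. The lower right entry is $z-b+h\tilde e+\OO(h^{3/2})$, with $\tilde e$ independent of $h$. Indeed, the coefficient of $\sqrt h$ is $-\langle M_1\psi_G,\psi_{\bar G}\rangle$, which vanishes by parity.

\emph{Quantization.} Let $\mathcal E=\mathcal G^{-1}-\frac h{2i}\mathcal G^{-1}\{\mathcal G,\mathcal G^{-1}\}$. The composition formula, applied to all complex translates, shows that $\Op(\mathcal E)$ is a two-sided inverse of $\Op(\mathcal G)$ modulo $\OO(h^2)$ in the operator-valued version of $\mathcal A$. By a Neumann series, $\Op(\mathcal G)^{-1}=\Op(\mathcal E)+\OO(h^2)$ in that norm. We define $-E(z)$ as the lower right entry of this inverse.

The lower right entry of the Poisson bracket term is $h$ times a quantity converging at rate $\sqrt h$, again by \eqref{eq.taylor}. With \eqref{eq.beals}, this gives the expansion of the symbol. The spectral statement is the Schur complement formula. (The same parametrix argument for $M+1$ shows that $\Op(M)$ is self-adjoint on $L^2(\R^n;\B^2)$.)

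For real $z$, the operator $\Op(\mathcal G)$ is self-adjoint and commutes with $(X,t)\mapsto(-X,-t)$. If $y\mapsto-y$ is an isometry, it also commutes with complex conjugation. These properties pass to $E(z)$ and give the symmetries of its symbol.
\end{proof}

Let $\nu_1(z)\leq\nu_2(z)$ be the first two min-max values of $E(z)$. Cauchy's inequality gives $E'(z)=-1+\OO(h)$, so all the difference quotients of $\nu_k$ equal $-1+\OO(h)$. By Theorem \ref{thm.scal}, $\nu_k(b_0)=\OO(h)$. Hence $\nu_k$ has a unique zero $z_k=b_0+\OO(h)$, and Proposition \ref{prop.eff} gives $\lambda_k(h)=hz_k$. Since $\nu_1(z_1)=\nu_2(z_2)=0$,
\[\lambda_2(h)-\lambda_1(h)=h\,(1+\OO(h))\big(\nu_2(z_1)-\nu_1(z_1)\big).\]
Theorem \ref{thm.main} now follows from Theorem \ref{thm.scal} applied to $P=E(z_1)+z_1-b_0$, whose symbol is $b-b_0+h\,e(\cdot,b_0)+\OO(h^{3/2})$.

\subsection{Proof of Theorem \ref{thm.el}}
We may assume that $\min V=0$. A partial Fourier transform in $y$ turns $\mathscr P_h$ into $\Op(p)$, where
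\[p=|\xi|^2+|\eta-\mathsf Bx|^2+V(x,y).\]
The position is now $(x,\eta)$ and the momentum is $(\xi,-y)$. For $V=V^0$, the function $p$ satisfies (a) and (b) for every $R_0$. The sets \eqref{eq.Kel} are bounded locally uniformly, by strict concavity. The distance truncated at $R_0$ increases with $R_0$, so the corresponding sets $\Gamma$ stay in a fixed compact set for $R_0\geq1$. Hence, for $R_0$ large, the truncation is inactive near $\Gamma$ and (c) holds. We fix such an $R_0$, and $R>R_0$.

It remains to make the symbol bounded. Let $\mathsf m=1+|\Re\xi|^2+|\Re(\eta-\mathsf Bx)|^2$. For $\Lambda$ large we have $\Re p+\Lambda\geq\mathsf m$ on the tube, and all the derivatives of $p$ are $\OO(\mathsf m)$. Therefore $\Op(p+\Lambda)\Op((p+\Lambda)^{-1})=1+\OO(h^2)$ in $\mathcal A$. By \eqref{eq.beals},
\[P:=\Lambda^{-1}-(\Op(p)+\Lambda)^{-1}=\Op\big(p_0+\OO(h^2)\big),\qquad p_0=\Lambda^{-1}-(p+\Lambda)^{-1}.\]
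For $V=V^0$, the symbol $p_0$ is admissible, with the same sets $K$ as $p$. Indeed, $\Re(1/w)\leq1/\Re w$ when $\Re w>0$, and $s\mapsto-(s+\Lambda)^{-1}$ is increasing and concave. The zero-energy orbits of $p_0$ and $p$ are the same curves, and the gap of $\mathscr P_h$ is $\Lambda^2(1+\OO(h))$ times that of $P$. We conclude by Theorem \ref{thm.scal}.

\section{The one-well operator and its groundstate}\label{sec.one}

We now start the proof of Theorem \ref{thm.scal}. The objects $K,d,S,\Gamma$ always refer to $p^0$. Since $K(x)$ contains a fixed ball for large $x$, the distance $d$ is proper and minimizing curves exist. The function $d_\ell$ is $R_0$-Lipschitz and grows at least linearly.

\begin{notation}
The constants $c,C>0$ are independent of $h$ and of $(p_0,p_1)$, provided that $\|p_0-p^0\|_\T$ is small. We write $A\lesssim B$, or $A=\tilde\OO(B)$, if for every $\epsilon>0$ there is $\delta>0$ such that $|A|\leq e^{\epsilon/h}B$ when $\|p_0-p^0\|_\T\leq\delta$ and $h$ is small. Only finitely many such estimates are used, and $\epsilon$ is fixed at the very end.
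\end{notation}

\subsection{The eikonal equation}
Let $H(x,q)=-p^0(x,iq)$. It is real, even and strictly convex in $q$. The point $(x_\ell,0)$ is a hyperbolic fixed point of its Hamiltonian flow.

\begin{lemma}\label{lem.geo}
The function $d_\ell$ is analytic near $\Gamma\setminus\{x_r\}$ and has a non-degenerate minimum at $x_\ell$. The graph of $\nabla d_\ell$ is there a piece of the unstable manifold of $(x_\ell,0)$. The minimal geodesics are integral curves of $Y^0=\partial_qH(x,\nabla d_\ell)$, and $x_\ell$ is a source of $Y^0$.
\end{lemma}

\begin{proof}
By (c), $K(x)=\{H(x,\cdot)\leq0\}$ near $\Gamma$. So the metric is there a smooth Finsler metric outside the wells, and its geodesics are the projections of the zero-energy orbits of $H$. A minimizer from $x_\ell$ to a point close to $\Gamma\setminus\{x_r\}$ stays close to $\Gamma$ and avoids $x_r$. It therefore lifts to an orbit in the unstable manifold. Near $x_\ell$, this manifold is the graph of the gradient of an analytic function with positive definite Hessian. Integrating $q\cdot\dd x$ along the minimizers shows that this function is $d_\ell$.

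Let now $x\in\Gamma$ be distinct from the wells, and let $x',x''$ be close to $x$. Let $q'$ be the final momentum of a minimizer from $x_\ell$ to $x'$. Deforming the last part of this minimizer gives
\[d_\ell(x'')\leq d_\ell(x')+q'\cdot(x''-x')+C|x''-x'|^2.\]
The analogous inequality holds for $d_r$, and $d_\ell+d_r$ is minimal at $x$. Hence the final momentum $q$ at $x$ is unique, and
\[d_\ell(x'')=d_\ell(x)+q\cdot(x''-x)+\OO(|x''-x|^2).\]
Choosing $x''-x'$ parallel to $q-q'$ and of length $|x'-x|$, we get $|q'-q|\leq C|x'-x|$.

It follows that, for a fixed large $T$, all the points $(x',q')$ lie in the time-$T$ image of the local unstable manifold. This analytic $n$-manifold has, above each $x'$ near $x$, a point at distance $\OO(|x'-x|)$ from $(x,q)$. Its tangent space thus projects onto $\R^n$, and it is locally a graph. This graph is that of $\nabla d_\ell$.
\end{proof}

Set $\Gamma_1=\Gamma\cap\{d_\ell\leq2S/3\}$. Extend $d_\ell$ holomorphically to a thin complex neighborhood of $\Gamma_1$, on which $|\Re\nabla d_\ell|<R_0$. The points whose backward $Y^0$-orbit stays in this neighborhood and tends to $x_\ell$ form an open set containing $\Gamma_1$. By the converse Lyapunov theorem \cite{Ku}, this set carries a smooth proper function $\rho\geq0$ which vanishes only at $x_\ell$ and has a positive derivative along $Y^0$ elsewhere. We scale it so that $\rho<1$ on $\Gamma_1$, and we write $\U_s=\{\rho<s\}$.

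For $p_0$ close to $p^0$, the minimum of $p_0$ is attained at two non-degenerate real points $\pm(x_*,y_*)$, with $(x_*,y_*)$ close to $(x_\ell,0)$. Consider the flow of $-i$ times the Hamiltonian field of $p_0$. The unstable manifold of $(x_*,y_*)$ is a complex Lagrangian manifold in $\{p_0=0\}$, and its compact parts depend continuously on $p_0$. The set $\U_7$ is contractible, so this manifold contains the graph $y=i\nabla\Phi(x)$ of a function $\Phi$ holomorphic on $\U_7$, with
\[p_0(x,i\nabla\Phi)=0,\qquad\Phi(x_*)=0,\qquad\Phi\to d_\ell\ \text{ uniformly as }p_0\to p^0.\]
Let $Y=-i\partial_yp_0(x,i\nabla\Phi)$. Along its flow, $\rho$ increases at a rate at least $c$ in $\{1\leq\rho\leq6\}$. The backward orbits starting in $\U_6$ converge to $x_*$ at a uniform exponential rate. For $u$ holomorphic we may therefore define
\[\mathsf Su(x)=\int_0^\infty\big(u(e^{-tY}x)-u(x_*)\big)\dd t,\qquad\text{so that}\quad Y\mathsf Su=u-u(x_*).\]

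\subsection{An exponentially accurate quasimode}
Let $\tau(x)=\frac12\operatorname{div}Y+p_1(x,i\nabla\Phi)$, and set
\[\mu_0=\tau(x_*),\qquad a_0=e^{-\mathsf S\tau}.\]
Fix $\theta\in C_c^\infty(\U_1\cap\R^n)$, equal to $1$ near $\Gamma_1$ and supported in $\{d_r>S/4\}$.

\begin{proposition}\label{prop.wkb}
There are a holomorphic function $a=a_0(1+\OO(h))$ on $\U_2$ and a number $\tilde\mu=h\mu_0+\OO(h^2)$ such that $f=\theta ae^{-\Phi/h}$ satisfies
\[(P-\tilde\mu)f\lesssim e^{-d_\ell/h}\ \text{ on }\R^n,\qquad(P-\tilde\mu)f\lesssim e^{-(d_\ell+c)/h}\ \text{ on a fixed neighborhood of }\Gamma_1.\]
\end{proposition}

\begin{proof}
\emph{An integral formula.} The standard symbol of $P$ is
\[\tilde p=p_0+hp_1+\tfrac h{2i}\partial_x\cdot\partial_yp_0+\OO(h^2)\quad\text{in }\HH(\T).\]
Take $L>R$, and define $\mathsf D=(L^2-\Delta_v)^n$ and
\[k(x,v)=(2\pi)^{-n}\int_{\R^n}e^{iv\cdot y}\,\tilde p(x,y)\,(L^2+y\cdot y)^{-n}\dd y.\]
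The function $k$ is holomorphic in $x$. A shift of contour gives $|k|\leq Ce^{-R_1|v|}$ for some $R_1>R_0$. Moreover,
\begin{equation}\label{eq.kernel}
Pu(x)=\int k(x,v)\,\mathsf D[u(x-hv)]\,\dd v,\qquad\int k(x,v)\,\mathsf D[e^{v\cdot q}]\,\dd v=\tilde p(x,iq).
\end{equation}
For any $a$ bounded on $\U_2$ we have, for real $x$ and $v$,
\begin{equation}\label{eq.tail}
\mathsf D[f(x-hv)]\lesssim e^{-d_\ell(x-hv)/h}\leq e^{-d_\ell(x)/h}e^{R_0|v|}.
\end{equation}
This proves the first estimate. It also shows that, for each fixed $\sigma>0$, the region $|v|\geq\sigma/h$ contributes $\tilde\OO(e^{-(d_\ell+c)/h})$ to $Pf$.

\emph{The transport equations.} Let $F_0=a_0e^{-\Phi/h}$. Take $\sigma$ small and define, on $\U_5$,
\[c_\alpha(x)=\frac{(-1)^{|\alpha|}}{\alpha!}\int_{|v|\leq\sigma/h}k(x,v)\,\mathsf D\Big[v^\alpha\frac{F_0(x-hv)}{F_0(x)}\Big]\dd v.\]
The quotient is $\OO(e^{R_0|v|})$ on a unit polydisc around $v$. Cauchy's inequalities in $v$ thus give $|c_\alpha|\leq C^{|\alpha|+1}$. The quotient also equals
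\[e^{v\cdot\nabla\Phi}\Big(1-\frac h2\Phi''v\cdot v-h\frac{v\cdot\nabla a_0}{a_0}\Big)+\OO\big(h^2\langle v\rangle^4e^{R_0|v|}\big).\]
Using \eqref{eq.kernel} and its $q$-derivatives, we find $c_{e_j}=Y_j+\OO(h)$ and
\[c_0=p_0(x,i\nabla\Phi)+h\big(\tau+Ya_0/a_0\big)+\OO(h^2)=h\mu_0+\OO(h^2).\]
So, formally,
\[F_0^{-1}PF_0=\sum_\alpha c_\alpha(h\partial)^\alpha=h\Big(\mu_0+Y+\sum_{j\geq1}Q_j\Big).\]
Here $Q_j=h^j\sum_{|\alpha|=j+1}c_\alpha\partial^\alpha$ for $j\geq2$, and $Q_1$ is $h$ times an operator of order two with bounded holomorphic coefficients. Set $g_0=1$ and, for $k\geq1$,
\[\mu_k=\sum_{j=1}^k(Q_jg_{k-j})(x_*),\qquad g_k=\mathsf S\sum_{j=1}^k(\mu_j-Q_j)g_{k-j}.\]
Then $g_k(x_*)=0$ and $Yg_k=\sum_{j=1}^k(\mu_j-Q_j)g_{k-j}$ for $k\geq1$.

\emph{Growth of the coefficients.} We claim that
\begin{equation}\label{eq.gevrey}
|\mu_k|\leq(C_1hk)^k,\qquad\sup_{\U_2}|g_k|\leq(C_1hk)^k.
\end{equation}
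Fix an integer $N\geq1$. For $0\leq k\leq N$, define
\[\|u\|_k=\sup_{\rho<5-k/N}e^{-N(\rho-2)_+}|u|.\]
Let $1\leq j\leq k\leq N$, $\|u\|_{k-j}\leq1$ and $\rho(x)<5-k/N$. Cauchy's inequalities on a polydisc of radius $cj/N$ give
\[|Q_ju(x)|\leq(ChN)^jNe^{N(\rho(x)-2)_+}.\]
If $s=\min(1,2-\rho(x))\geq j/N$, we can use instead a polydisc of radius $cs$, on which $|u|\leq1$. This gives $|Q_ju(x)|\leq h^j(Cj/s)^{j+1}\leq(ChN)^jN(Ns)^{-2}$. Altogether,
\[|Q_ju|\leq(ChN)^jN\,\omega(\rho),\qquad\omega(\rho)=\begin{cases}e^{N(\rho-2)},&\rho\geq2,\\ \big(1+N\min(1,2-\rho)\big)^{-2},&\rho<2.\end{cases}\]
In particular, $|Q_ju|\leq4(ChN)^j/N$ on $\U_{3/2}$.

We now apply $\mathsf S$. The part of a backward orbit lying in $\{\rho\geq1\}$ is traversed in a bounded time, and $\int_1^\rho N\omega\leq1+e^{N(\rho-2)_+}$. On the remaining part, we use the bound on $\U_{3/2}$, Cauchy's inequality at $x_*$, and the exponential convergence to $x_*$. We obtain the first two estimates below; the third follows from the same splitting of the orbit:
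\[\|\mathsf SQ_ju\|_k\leq(ChN)^j\|u\|_{k-j},\quad|Q_ju(x_*)|\leq\frac{(ChN)^j}N\|u\|_{k-j},\quad\|\mathsf Su\|_k\leq C\|u\|_k.\]
Put $\varkappa=\sum_{j\geq1}(C/C_1)^j$, and take $C_1$ so large that $(C+1)\varkappa\leq1$. An induction on $k\leq N$ gives
\[|\mu_k|\leq\frac\varkappa N(C_1hN)^k,\qquad\|g_k\|_k\leq\Big(\frac{Ck\varkappa}N+\varkappa\Big)(C_1hN)^k\leq(C_1hN)^k.\]
The choice $N=k$ proves \eqref{eq.gevrey}.

\emph{Summation.} Take $N=\lfloor\epsilon_0/h\rfloor$, with $\epsilon_0>0$ small and fixed. Set
\[g=\sum_{k\leq N}g_k=1+\OO(h),\qquad a=a_0g,\qquad\tilde\mu=h\sum_{k\leq N}\mu_k.\]
On $\U_1$, Cauchy's inequalities and \eqref{eq.gevrey} give
\[\Big(Y+\sum_{j=1}^N(Q_j-\mu_j)\Big)g=\sum_{\substack{j,k\leq N\\ j+k>N}}(Q_j-\mu_j)g_k=\OO\big(N^2(ChN)^N\big)=\OO(e^{-c/h}).\]
Let $x$ be real and close to $\Gamma_1$, so that $\theta(x-hv)=1$ for $|v|\leq\sigma/h$. In \eqref{eq.kernel}, replace $g(x-hv)$ by its Taylor polynomial of degree $N+1$. The resulting error is at most
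\[C|F_0(x)|\int e^{-(R_1-R_0)|v|}\big(Ch\langle v\rangle\big)^{N+2}\dd v\leq|F_0(x)|(ChN)^N.\]
Together with \eqref{eq.tail}, this proves the second estimate.
\end{proof}

\subsection{Agmon estimates and approximation of the groundstate}
Let $\Sigma_r\geq0$ be smooth, supported in $\{d_r<S/10\}$ and positive at $x_r$. The one-well operator is $P_\ell=P+\Sigma_r(x)$. Its principal symbol has a unique minimum, which is non-degenerate. By the harmonic approximation \cite[Chapter 14]{DS}, its lowest eigenvalue $\mu$ is simple, lies at distance at least $ch$ from the rest of the spectrum, and satisfies
\[\mu=\frac h2\sum_j\omega_j+hp_1(x_*,y_*)+o(h).\]
Here $\pm i\omega_j$ are the eigenvalues of the linearized Hamiltonian field at the well. The $\omega_j>0$ are also the eigenvalues of $Y'(x_*)$, so $\mu=h\mu_0+o(h)$.

We call \emph{weight} a Lipschitz function $\psi$ whose gradient has compact support and belongs to $K(x)$ for almost every $x$.

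\begin{lemma}\label{lem.agmon}
For every weight $\psi$, we have $\|e^{\psi/h}Pu\|\lesssim\|e^{\psi/h}u\|$. If $\psi(x_\ell)=0$, then
\[\|e^{\psi/h}u\|\lesssim\|e^{\psi/h}(P_\ell-\mu)u\|+\|u\|.\]
\end{lemma}

\begin{proof}
We may assume that $\psi(x_\ell)=0$. Compose $\psi$ with a non-decreasing $1$-Lipschitz function which is close to the identity, vanishes near $0$ and is constant near $\psi(x_r)$. This gives a weight which is constant near both wells. Multiply it by $1-\epsilon$ and mollify. For $q\in K(x)$, concavity gives $p^0(x,i(1-\epsilon)q)\geq\epsilon\,p^0(x,0)$. Using concavity once more for the mollification, we obtain a smooth function $\varphi$, as close to $\psi$ as we wish, such that $\nabla\varphi$ has compact support and
\[|\nabla\varphi|\leq R_0,\qquad\varphi=0\ \text{near }x_\ell,\qquad p^0(x,i\nabla\varphi)\geq0,\]
with equality in the last inequality only at the wells.

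Write $\varphi(x)-\varphi(x')=(x-x')\cdot\bar q(x,x')$ with $|\bar q|\leq R_0$, and shift the contour by $i\bar q$ in the integral defining $P$. This gives
\[e^{\varphi/h}Pe^{-\varphi/h}=\Op\big(p_0(x,y+i\nabla\varphi)\big)+\OO(h),\]
and the first estimate follows. Let $\Sigma_0\geq0$ be a bump function, positive at $x_\ell$ and supported where $\varphi=0$. By (a) and (b), if $p_0$ is close enough to $p^0$, then
\[\Re p_0(x,y+i\nabla\varphi)+\Sigma_r+\Sigma_0\geq c_\varphi>0.\]
G\aa rding's inequality, applied to $e^{\varphi/h}u$, gives the second estimate.
\end{proof}

Let $\bar d_\ell=\min(d_\ell,S)$, $\bar d_r=\min(d_r,S)$ and $\psi_\ell=\min(S-\bar d_r,2S/3)$. These three functions are weights. Set $f_\ell=f/\|f\|$. By Laplace's method,
\begin{equation}\label{eq.norm}
\|f\|^2\sim(\pi h)^{n/2}\det\big(\Re\Phi''(x_*)\big)^{-1/2}.
\end{equation}

\begin{proposition}\label{prop.approx}
A normalized groundstate $u_\ell$ of $P_\ell$ can be chosen so that
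\[\|e^{\bar d_\ell/h}u_\ell\|\lesssim1,\qquad\|e^{\psi_\ell/h}(u_\ell-f_\ell)\|\lesssim e^{-c/h}.\]
\end{proposition}

\begin{proof}
The first estimate follows from Lemma \ref{lem.agmon}. Next, $0\leq\psi_\ell\leq d_\ell$, and $\psi_\ell=d_\ell$ only on $\Gamma_1$. Since $\Sigma_rf=0$, Proposition \ref{prop.wkb} gives
\[\|e^{\psi_\ell/h}(P_\ell-\tilde\mu)f_\ell\|\lesssim e^{-c/h},\qquad\|e^{\psi_\ell/h}f_\ell\|\lesssim1.\]
We know that $\tilde\mu=\mu+o(h)$. The spectral theorem thus yields $|\mu-\tilde\mu|+\|u_\ell-f_\ell\|\lesssim e^{-c/h}$ for a suitable phase of $u_\ell$. It remains to apply Lemma \ref{lem.agmon} to $u_\ell-f_\ell$ with the weight $\psi_\ell$.
\end{proof}

\section{The interaction term}\label{sec.w}

The reflection $x\mapsto-x$ commutes with $P$. It maps $u_\ell,f_\ell,\Sigma_r,P_\ell$ to objects which we denote by $u_r,f_r,\Sigma_\ell,P_r$. Let $\chi$ be any smooth real function with
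\begin{equation}\label{eq.chi}
\chi=1\ \text{ on }\{d_r\leq2S/5\},\qquad\chi=0\ \text{ on }\{d_r\geq3S/5\}.
\end{equation}
This section proves the following formula, in which only the quasimodes appear.

\begin{proposition}\label{prop.w}
We have $\lambda_1(P),\lambda_2(P)=\OO(h)$ and
\[\lambda_2(P)-\lambda_1(P)=2|w_h|+\tilde\OO(e^{-(S+c)/h}),\qquad w_h=\langle[P,\chi]f_\ell,f_r\rangle.\]
\end{proposition}

\begin{proof}
Take a smooth partition $\chi_\ell^2+\chi_r^2=1$ with $\chi_\ell\Sigma_r=\chi_r\Sigma_\ell=0$. Then
\[P=\chi_\ell P_\ell\chi_\ell+\chi_rP_r\chi_r+\OO(h^2),\]
so the spectral subspace of $P$ below $\mu+ch$ has dimension at most two.

We have $(P-\mu)u_\ell=-\Sigma_ru_\ell$. Let $w=\langle\Sigma_ru_\ell,u_r\rangle$. This number is real, since the product of $P-\mu$ with the reflection is self-adjoint. As $\bar d_\ell+\bar d_r\geq S$, Proposition \ref{prop.approx} gives
\[\|\Sigma_ru_\ell\|\lesssim e^{-9S/10h},\qquad|w|+|\langle u_\ell,u_r\rangle|\lesssim e^{-S/h}.\]
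Thus $u_\ell\pm u_r$ are quasimodes of opposite parities, with error $\tilde\OO(e^{-9S/10h})$. Their Rayleigh quotients are $\mu\mp w+\tilde\OO(e^{-9S/5h})$. In each parity sector, $P$ has therefore exactly one eigenvalue below $\mu+ch$, and it is exponentially close to $\mu$. By the Kato--Temple inequality, this eigenvalue differs from the Rayleigh quotient by $\tilde\OO(e^{-9S/5h})$. Hence
\[\lambda_2(P)-\lambda_1(P)=2|w|+\tilde\OO(e^{-9S/5h}).\]

Since $\chi\Sigma_r=\Sigma_r$ and $\chi\Sigma_\ell=0$, the eigenvalue equations give $w=\langle[P,\chi]u_\ell,u_r\rangle$. To replace the groundstates by the quasimodes, write
\[[P,\chi]=(1-\chi)P\chi-\chi P(1-\chi).\]
On $\supp(1-\chi)$ we have $\psi_\ell=S-\bar d_r$. Apply the first estimate of Lemma \ref{lem.agmon}, with the weight $\psi_\ell$ for the first term and $S-\bar d_r$ for the second. We get
\[\langle[P,\chi]v,u\rangle\lesssim e^{-S/h}\,\|e^{\psi_\ell/h}v\|\,\|e^{\bar d_r/h}u\|.\]
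By Proposition \ref{prop.approx}, it follows that $\langle[P,\chi](u_\ell-f_\ell),u_r\rangle\lesssim e^{-(S+c)/h}$.

Only the first condition in \eqref{eq.chi} was used in this last bound, and $\tilde\chi(x)=1-\chi(-x)$ satisfies it too. By reflection,
\[\langle[P,\chi]f_\ell,u_r-f_r\rangle=\langle f_r,[P,\tilde\chi](u_\ell-f_\ell)\rangle\lesssim e^{-(S+c)/h}.\]
Therefore $w=w_h+\tilde\OO(e^{-(S+c)/h})$.
\end{proof}

\section{Estimate of the interaction integral}\label{sec.int}

For a holomorphic function $u$, write $u^*(x)=\overline{u(-\bar x)}$. Let
\[\Psi=\Phi+\Phi^*,\qquad F=d_\ell+d_r-S\geq0,\qquad\mathcal C=\Gamma\cap\supp\nabla\chi.\]
Near $\mathcal C$, the function $\Psi$ is holomorphic and tends to $S+F$ as $p_0\to p^0$.

\begin{lemma}\label{lem.int}
For every small enough neighborhood $\mathcal N$ of $\mathcal C$,
\[w_h=\frac h{\|f\|^2}\int_{\mathcal N}(Y\cdot\nabla\chi+r_h)\,aa^*e^{-\Psi/h}\dd x+\tilde\OO(e^{-(S+c)/h}),\qquad r_h=\OO(h).\]
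Where $\chi$ depends only on $s$, in some linear coordinates $(s,x')$, the function $r_h$ extends holomorphically in $x'$ with the same bound.
\end{lemma}

\begin{proof}
By \eqref{eq.kernel},
\[[P,\chi]f(x)=\int k(x,v)\,\mathsf D\big[(\chi(x-hv)-\chi(x))f(x-hv)\big]\dd v.\]
The integrand vanishes if $h|v|<\mathrm{dist}(x,\supp\nabla\chi)$. As in \eqref{eq.tail}, we deduce that
\[[P,\chi]f\lesssim e^{-(d_\ell+c\,\mathrm{dist}(\cdot,\,\supp\nabla\chi))/h}.\]
Also $f_r\lesssim e^{-d_r/h}$, and $f_r$ has compact support. So the complement of $\mathcal N$ contributes $\tilde\OO(e^{-(S+c)/h})$. On $\mathcal N$, we may restrict the integral to $|v|\leq\sigma/h$ with an error of the same type. The truncated integral has the stated holomorphy. Expanding $\chi(x-hv)-\chi(x)=-hv\cdot\nabla\chi+\OO(h^2|v|^2)$, as in the computation of $c_{e_j}$, shows that it equals $hf(Y\cdot\nabla\chi+\OO(h))$.
\end{proof}

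We shall take $\chi=\chi_0((\tilde d-S/2)/\eta)$, with $\eta>0$ small. Here $\chi_0$ is smooth and non-increasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, with $\chi_0'(0)<0$. The function $\tilde d$ is a smooth uniform approximation of $\bar d_r$, which we specify near $\Gamma$ in each case.

\subsection{The mirror-symmetric case: proof of Theorem \ref{thm.scal} (i)}
Here $\Phi=d_\ell$, and $Y$ and $\tau$ are real on $\R^n$. So $a_0$ converges uniformly to a positive function $a_{00}$ as $h\to0$. Choose $\tilde d=d_r$ near $\Gamma\cap\{S/4\leq d_r\leq3S/4\}$. Then $Y\cdot\nabla\chi\geq0$ near $\mathcal C$, with strict inequality on $\Gamma\cap\{d_r=S/2\}$. Fix a cutoff $\phi\geq0$, equal to $1$ near $\mathcal C$ and with support close to $\mathcal C$, and set
\[I(h)=\int\phi\,(Y\cdot\nabla\chi)\,a_{00}(x)a_{00}(-x)\,e^{-F/h}\dd x.\]
By Lemma \ref{lem.int}, for every small $\mathcal N$,
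\begin{equation}\label{eq.wI}
w_h=\frac{h\,e^{-S/h}}{\|f\|^2}\Big(I(h)+o(1)\int_{\mathcal N}e^{-F/h}\dd x+\OO(e^{-c/h})\Big).
\end{equation}

A Laplace integral with a non-negative analytic phase and a smooth compactly supported amplitude has an asymptotic expansion in the scale $h^\beta|\ln h|^k$. The exponents $\beta$ run through finitely many increasing arithmetic progressions of rationals, and $0\leq k<n$; see \cite[Chapter 7]{AGV}. Since $I(h)\geq ch^{n/2}$, the expansion of $I$ has a first non-zero term, and this term is positive:
\begin{equation}\label{eq.I}
I(h)\sim c\,h^\beta|\ln h|^k.
\end{equation}

It remains to bound the second integral in \eqref{eq.wI}. We have $H(x,\nabla d_\ell)=0$ and $H(x,\nabla d_\ell-\nabla F)=H(x,-\nabla d_r)=0$. Therefore
\[|Y\cdot\nabla F|\leq C|\nabla F|^2\leq CF,\]
where the second inequality holds because $F\geq0$. So the flow of $Y$ multiplies $F$ by a bounded factor in bounded time. This flow carries each point of $\mathcal C$ to $\Gamma\cap\{d_r=S/2\}$. Hence a small $\mathcal N$ is covered by finitely many open sets, each of which is mapped by the flow into a region where the amplitude of $I$ is bounded below. Changing variables and using \eqref{eq.I}, we get
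\[\int_{\mathcal N}e^{-F/h}\dd x\leq C\,I(Ch)=\OO(I(h)).\]
Part (i) follows from \eqref{eq.wI}, \eqref{eq.I}, \eqref{eq.norm} and Proposition \ref{prop.w}.

\subsection{Complex critical points: proof of Theorem \ref{thm.scal} (ii)}
Let $m_1,\dots,m_J$ be the midpoints of the minimal geodesics. Near $m_j$, use linear coordinates $(s,x')$ centered at $m_j$, with unit Jacobian and with $s=\nabla d_r(m_j)\cdot(x-m_j)$. We choose $\tilde d=S/2+s$ near $m_j$. This can be done by a $C^1$-small modification of $d_r$ near $m_j$, so that $\tilde d\neq S/2$ at the other points of $\Gamma$. Then we can take for $\mathcal N$ the union of the boxes $\{|s|\leq2\eta,\ |x'|\leq r_0\}$, with $\eta\ll r_0\ll1$.

By non-degeneracy, $F$ is uniformly convex in $x'$ on each box, and $F\geq c$ for $|x'|=r_0$. So, for $p_0$ close to $p^0$ and each real $s$, the function $\Psi(s,\cdot)$ has a unique complex critical point $x'_j(s)$ close to the geodesic, and it is non-degenerate.

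Let us show that the full gradient of $\Psi$ vanishes at $(s,x'_j(s))$. The map $(x,y)\mapsto(-\bar x,-\bar y)$ preserves $\{p_0=0\}$ and reverses the imaginary-time flow. It sends the graph of $i\nabla\Phi$ to that of $-i\nabla\Phi^*$, which is therefore a piece of the stable manifold of the right well. At $(s,x'_j(s))$, the covectors $i\nabla\Phi$ and $-i\nabla\Phi^*$ are two nearby zeros of $p_0(x,\cdot)$, and their difference is a multiple of $\dd s$. The derivative of $p_0$ in this direction is $iY\cdot\nabla s\neq0$. So the two covectors are equal, and $\nabla\Psi=0$.

Consequently, the critical value $S_j=\Psi(s,x'_j(s))$ does not depend on $s$. The point above $(0,x'_j(0))$ lies on an orbit $\gamma_j$ going from the left well to the right one. Integrating $\dd\Phi$ along the first part of this orbit and $\dd\Phi^*$ along the second gives
\[S_j=-i\int_{\gamma_j}y\cdot\dd x.\]
Clearly $S_j\to S$ as $p_0\to p^0$.

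For each $s$, we translate the ball $|x'|\leq r_0$ by $i\,\Im x'_j(s)$. This is allowed by Lemma \ref{lem.int}, and the boundary terms are $\tilde\OO(e^{-(S+c)/h})$. On the translated ball, $\Re\Psi$ is uniformly convex, with its minimum at $x'_j(s)$. Laplace's method and \eqref{eq.norm} give
\[2w_h=h^{\frac12}\sum_{j=1}^J\big(c_j+o(1)\big)e^{-S_j/h}+\tilde\OO(e^{-(S+c)/h}),\]
where
\begin{equation}\label{eq.cj}
c_j=\frac{2^{\frac{n+1}2}}{\sqrt\pi}\det\big(\Re\Phi''(x_*)\big)^{\frac12}\int_\R\frac1\eta\chi_0'\Big(\frac s\eta\Big)\,\frac{(Y\cdot\nabla s)\,a_{00}a_{00}^*}{\det(\partial_{x'}^2\Psi)^{1/2}}\Big|_{(s,x'_j(s))}\dd s
\end{equation}
and $a_{00}=\lim_{h\to0}a_0$. The last fraction is bounded away from zero and has a bounded derivative in $s$, with bounds depending only on $p^0$ and $C_0$. Hence $c_j\neq0$ if $\eta$ was chosen small enough.

Finally, take $\epsilon=c/4$ in the meaning of $\tilde\OO$, and then $\delta$ so small that $\Re S_j\leq S+c/4$ for all $j$. The remainders, here and in Proposition \ref{prop.w}, are then absorbed in the terms $o(1)$. This completes the proof of Theorem \ref{thm.scal}.

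\section{Examples}\label{sec.ex}

\subsection{Euclidean fields: proof of Corollary \ref{cor}}
Write $x=(x_1,x')$ and $y=(y_1,y')$. Set
\[V=-\big(1+e^{-(x_1^2-1)^2-|x'|^2}\big)e^{-|y|^2},\qquad U=\int_0^{y_1}V(x,t,y')\,\dd t.\]
Both functions are bounded and holomorphic in a tube with $R=4$. On Euclidean $\R^{2n}$, consider $\A_\varepsilon=y\cdot\dd x+\varepsilon U\dd x_1$, with $\varepsilon>0$ small.

The chart $(x,y+\varepsilon Ue_1)$ commutes with both reflections and turns $\A_\varepsilon$ into $\A^0$. In this chart, on a tube with $R=2$,
\[G^0=\mathrm{Id}+\OO(\varepsilon),\qquad b=n+\varepsilon V+\OO(\varepsilon^2).\]
The second formula holds because the first variation of $b$ is the sum of the coefficients of $\dd y_j\wedge\dd x_j$ in the perturbation of the field. So (1) and (2) of Assumption \ref{hyp} hold. It remains to study
\[p=(b-b_0)/\varepsilon=V+2+\OO(\varepsilon).\]
This function is even in $x$, in $y$, and in $(x',y')$. It satisfies (a), and by symmetry its wells are $\pm x_0e_1$, with $x_0$ close to $1$.

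Take $R_0=1$. For $|q|\leq1$ we have
\[\Re V(x,y+iq)-V(x,iq)\geq1-e^{-|y|^2}\cos(2y\cdot q)\geq c\min(1,|y|^2),\qquad\partial_y^2V(x,iq)\geq2.\]
The $\OO(\varepsilon)$ term has a purely imaginary $y$-gradient at $y=iq$, so it changes the first quantity by $\OO(\varepsilon\min(1,|y|^2))$. This proves (b). Condition (c) follows from $V(x,iq)+2\leq2-e$ for $|q|=1$.

For $|x_1|\leq x_0$, let $\kappa(x_1)\in[0,0.9]$ be the root of $p(x_1e_1,i\kappa e_1)=0$, and let $\kappa=0$ for the other values of $x_1$. Set $\mathsf m=\min(1,|x'|)$. Evenness in $(x',y')$ and the formula for $V$ give, for $|x_1|\leq2$ and small $q'\perp e_1$,
\[p\big(x,i(\kappa e_1+q')\big)\geq c\,\mathsf m^2-C\mathsf m|q'|-C|q'|^2.\]
So a curve in the slab $|x_1|\leq2$ has length at least $\int(\kappa|\dot x_1|+c\,\mathsf m|\dot x'|)\dd t$. By symmetry and convexity of $K$, equality holds on the segment joining the wells. Leaving the slab has a positive additional cost. Hence the segment is the only minimal geodesic, and $F\geq c|x'|^2$ near the origin. Theorem \ref{thm.main}\,(ii) applies with $J=1$ to all symmetric potentials close to $\A_\varepsilon$, and the corollary follows.

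\subsection{Electric wells in the plane}
\begin{proposition}\label{prop.plane}
Let $n=m=1$ and $\mathsf B\neq0$. Let $V^0=W(x)+1-e^{-y^2}$, where $W\geq0$ is even, bounded and holomorphic in a strip, has exactly two zeros, both non-degenerate, and satisfies $\liminf_\infty W>0$. Then the minimal geodesic is unique and non-degenerate.
\end{proposition}

\begin{proof}
We may assume that $\mathsf B>0$. Let $\mathsf T$ be the Legendre transform of $q\mapsto e^{q^2}-1$. Parametrized by Hamiltonian time, the minimal geodesics are the minimizers of
\[\int_\R\Big(\frac{\dot x^2}4+\mathsf T(\dot\eta)+W(x)+(\eta-\mathsf Bx)^2\Big)\dd t\]
among the curves joining the wells.

Take two minimizers, and translate them in time so that $x(0)=0$. The only term coupling $x$ and $\eta$ is $-2\mathsf Bx\eta$. So their componentwise maximum $(x_+,\eta_+)$ and minimum $(x_-,\eta_-)$ are minimizers too, and they solve the Euler--Lagrange system. The function $x_+-x_-\geq0$ vanishes at $t=0$, where the first equation gives
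\[0\leq\tfrac12(\ddot x_+-\ddot x_-)=-2\mathsf B(\eta_+-\eta_-)\leq0.\]
Hence $\eta_+-\eta_-\geq0$ also vanishes at $t=0$. Both differences then have zero derivative there, and the two solutions coincide. This proves uniqueness.

Suppose that the geodesic is degenerate. Then the unstable and stable manifolds of the wells have the same tangent plane along it, so there are two independent exponentially decaying Jacobi fields. Some non-trivial combination $(j_1,j_2)$ has $j_1(0)=0$. The second variation is non-negative, and it does not increase when $(j_1,j_2)$ is replaced by $(|j_1|,|j_2|)$. So this last pair is also a Jacobi field. The argument above, applied to the linearized system, shows that it vanishes identically, which is a contradiction.
\end{proof}

\end{document}
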